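\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{openproblem}{Open Problem}

\newcommand\ftwo{\mathbb{F}_{2}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand\img[1]{\mathrm{Im}(#1)}

\title{Extensions Beyond Nyberg's Bound and\\ Asymptotically Perfect Linear Codes of Covering Radius Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By a theorem of Nyberg, a function $F\colon \ftwo^n\to\ftwo^m$ can have all its derivatives balanced only if $m\le n/2$. We show that this bound disappears once a vanishing fraction of the derivatives is exempted: we construct quadratic functions $F\colon \ftwo^n\to\ftwo^{n-1}$ whose derivatives are balanced in every direction outside a subspace of arbitrarily large codimension. In particular, a quadratic function on $\ftwo^n$ can have linearity $2^n$ and still satisfy the APN condition for almost all input differences. As the main application, we prove that the shortest binary linear code with redundancy $r$ and covering radius $2$ has length $(1+o(1))\,2^{(r+1)/2}$, which matches the sphere-covering bound. Hence the asymptotic covering density of binary linear codes of radius $2$ equals $1$. This settles the case of radius $2$ in Problem~40 of Green's list, where the best known bound was $2601/2048\approx 1.27$. For radius $3$, we lower the best known bound from $1.35935$ to $4/3$.
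\end{abstract}

\section{Introduction}
Consider a vectorial Boolean function $F\colon\ftwo^n\to\ftwo^m$ and a non-zero $\alpha\in\ftwo^n$. The derivative $D_\alpha F\colon x\mapsto F(x)+F(x+\alpha)$ is \emph{balanced} if it takes all values in $\ftwo^m$ equally often. Since $D_\alpha F(x)=D_\alpha F(x+\alpha)$, one balanced derivative requires $m\le n-1$. If all derivatives are to be balanced, Nyberg's bound~\cite{Nyberg} requires much more, namely $m\le n/2$.

The extreme case $m=n-1$ governs the question of how large the linearity of an APN function can be. Indeed, $x\mapsto (F(x),0)$ is APN precisely if all derivatives of $F\colon\ftwo^n\to\ftwo^{n-1}$ are balanced. Beierle, Leander and Perrin~\cite{BLP} studied the quadratic APN functions that come closest to having a zero component. Up to EA-equivalence, these are the \emph{0-extensions}
\begin{equation}
\label{eq:zero-ext}
T\colon \ftwo^n\times\ftwo\to\ftwo^n\times\ftwo,\qquad (x,y)\mapsto \big(G(x)+yL(x),\ y\,\ell(x)\big),
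\end{equation}
with $G$ quadratic, $L$ and $\ell$ linear, and $\ell\ne0$. By~\cite[Thm.~1]{BLP}, such a function is APN if and only if $G$ is APN and its ortho-derivative $\pi_G$ satisfies
\begin{equation}
\label{eq:criterion}
\langle \pi_G(\alpha),L(\alpha)\rangle=1
\end{equation}
for every non-zero $\alpha$ in the hyperplane $\ker\ell$. Having~\eqref{eq:criterion} for all $\alpha\neq 0$ would allow $\ell=0$, which Nyberg's bound excludes for $n\geq 2$.

We prove that this obstruction can be confined to an arbitrarily small subspace. For every $s$ and all large $n$, there is a quadratic $F\colon\ftwo^n\to\ftwo^{n-1}$ such that $D_\alpha F$ is balanced for all $\alpha$ outside a subspace of codimension at least $s$ (Theorem~\ref{thm:main}). Accordingly, the APN condition for $G$ and Equation~\eqref{eq:criterion} can hold simultaneously for almost all $\alpha$ (Corollary~\ref{cor:apn}). For comparison, projecting the output of a quadratic APN function along a random non-zero vector gives a function for which about half of the derivatives are balanced on average.

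The construction has two steps. In Section~\ref{sec:tight}, we introduce \emph{tight} extensions, which add many variables at once and are allowed to have too many of them. The reason for admitting this surplus is that tight extensions can be glued along the lines of the plane $\F_{2^s}^2$ without any loss, and each gluing doubles the codimension of the exceptional subspace. In Section~\ref{sec:functions}, we remove the surplus by one more extension, which keeps the function quadratic.

These functions solve a problem on covering codes. Let $\ell_2(r,R)$ be the smallest length of a binary linear code with redundancy $r$ and covering radius at most $R$, and let
\[
f(R)\coloneqq\liminf_{r\to\infty}\ 2^{-r}\sum_{i=0}^{R}\binom{\ell_2(r,R)}{i}
\]
be the asymptotic covering density of such codes. The sphere-covering bound says that $f(R)\ge1$, and Hamming codes give $f(1)=1$. The behaviour of $f(R)$ is the subject of Problem~40 in Green's list~\cite{Green}, and it was open whether $f(2)=1$. In Section~\ref{sec:codes}, we show that
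\[
\ell_2(r,2)=(1+o(1))\,2^{(r+1)/2}
\]
as $r\to\infty$ through all integers (Theorem~\ref{thm:radius2}). Hence $f(2)=1$. We also obtain $f(3)\le 4/3$ (Theorem~\ref{thm:radius3}).

Our functions are not APN, because the APN condition fails on the exceptional subspace. The existence of an infinite family of quadratic APN functions with maximum linearity~\cite[Open Problem~4]{BLP} therefore stays undecided, and so does the value of $f(R)$ for $R\ge3$. We return to these questions in Section~\ref{sec:open}.

\subsection{Related Work}
Quadratic APN functions on $\ftwo^n$ with linearity $2^{n-1}$ were classified for $n=8$ in~\cite{BLP}. Beierle and Carlet~\cite{BC} proved that Gold functions and switched cube functions have no APN 0-extension in dimension greater than $5$. Restrictions on the Walsh spectra of quadratic APN functions are given in~\cite{BGKV}. Beierle and K\"olsch~\cite{BK} give linearity bounds for general APN functions, and they ask whether the linearity is always at most $C\cdot2^n$ for an absolute constant $C<1$. Czerwinski and Pott~\cite{CP} turned APN functions of high linearity into large Sidon sets, which is the packing counterpart of the connection used here.

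For covering codes, the standard reference is~\cite{CHLL}. If linearity is not required, codes of radius $2$ with density tending to $1$ were found by Struik~\cite{Struik}. For linear codes, the bound $f(2)\le729/512\approx1.4238$ of Davydov and Drozhzhina-Labinskaya~\cite{DDL} stood for over thirty years. It was lowered to about $1.3203$ by Davydov, Marcugini and Pambianco~\cite{DMP}, and then to $2601/2048$ in~\cite{Wu,DMPW}. The bound $f(3)\le1.35935$ is from~\cite{DMPW}. These records come from lifting a fixed short code by Davydov's $q^m$-concatenation~\cite{Davydov}, which essentially keeps the density of the starting code.

We use several known ideas. As in~\cite{Davydov}, the columns of our parity-check matrices are grouped into large affine subspaces. Proposition~\ref{prop:kernel} is a variant of Higman's linearization trick~\cite{Higman}. For even redundancy, we rely on a theorem of Kabatyanskii and Panchenko~\cite{KP}, which is the only external result needed for our theorems. The construction for radius $3$ follows the pattern of the blockwise direct sums that Etzion and Greenberg~\cite{EG} and Struik~\cite{Struik} applied to the non-linear Preparata codes.

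\section{Notation and Preliminaries}
All vector spaces are finite-dimensional over $\ftwo$, and the zero space is allowed. The words \emph{linear} and \emph{bilinear} refer to $\ftwo$ unless another field is named. We write $\mathcal L(\V,\W)$ for the space of linear mappings from $\V$ to $\W$, and $A+B\coloneqq\{a+b\mid a\in A,\ b\in B\}$ for subsets $A,B$ of a vector space.

A function $F\colon\V\to\W$ has algebraic degree at most $2$ if and only if
\[
B_F(\alpha,x)\coloneqq F(x+\alpha)+F(x)+F(\alpha)+F(0)
\]
is bilinear, and it is \emph{quadratic} if in addition $B_F\neq0$. In this case, $D_\alpha F$ and the linear mapping $B_F(\alpha,\cdot)$ differ by a constant, and $B_F(\alpha,\alpha)=0$.

We say that $F\colon\ftwo^n\to\ftwo^n$ is \emph{APN in direction} $\alpha\neq0$ if $D_\alpha F$ takes no value more than twice. It is \emph{APN} if this holds in every direction. If $F$ is quadratic and APN in direction $\alpha$, the image of $B_F(\alpha,\cdot)$ is a hyperplane. The non-zero vector orthogonal to it is the value $\pi_F(\alpha)$ of the \emph{ortho-derivative}. The \emph{linearity} of $F$ is the maximum of $\lvert\sum_x(-1)^{\langle\beta,F(x)\rangle+\langle\gamma,x\rangle}\rvert$ over all $\beta\ne0$ and all $\gamma$. It equals $2^n$ if some coordinate of $F$ is zero.

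In terms of the columns of a parity-check matrix, $\ell_2(r,R)$ is the smallest size of a set $S\subseteq\ftwo^r$ such that every vector of $\ftwo^r$ is a sum of at most $R$ elements of $S$. For $R=2$ and $N=\lvert S\rvert$, counting sums gives $2^r\le1+N+\binom N2\le (N+1)^2/2$. Therefore,
\begin{equation}
\label{eq:sphere}
\ell_2(r,2)\ge 2^{(r+1)/2}-1 .
\end{equation}

\section{Tight Extensions}
\label{sec:tight}
We consider functions of the shape
\begin{equation}
\label{eq:standard}
F\colon\V\times\U\to\W,\qquad (p,x)\mapsto Q(p)+M(p,x),
\end{equation}
where $\V\neq\{0\}$, the function $Q\colon\V\to\W$ has algebraic degree at most $2$, and $M\colon\V\times\U\to\W$ is bilinear. Thus, $F$ extends $Q$ by $\dim\U$ new variables. For $\dim\U=1$, this is the shape of the standard form in~\cite{BLP}. We call the pair $(Q,M)$ an \emph{extension of type} $(\dim\V,\dim\U,\dim\W)$, and we write $M_a\coloneqq M(a,\cdot)$. Note that
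\begin{equation}
\label{eq:polar}
B_F\big((a,b),(p,x)\big)=B_Q(a,p)+M_p(b)+M_a(x).
\end{equation}

We say that $M$ has \emph{corank} $c$ if $\img{M_a}$ has codimension $c$ in $\W$ for every non-zero $a\in\V$. We say that $M$ is \emph{non-singular} if $M_a$ is injective for every non-zero $a\in\V$.

\begin{definition}
An extension $(Q,M)$ is called \emph{tight} if the following two conditions hold.
\begin{enumerate}
\item[(T1)] $M$ has corank $\dim\V-1$.
\item[(T2)] $B_Q(a,p)\notin\img{M_a}+\img{M_p}$ for all distinct non-zero $a,p\in\V$.
\end{enumerate}
\end{definition}

The next proposition explains the definition.

\begin{proposition}
\label{prop:balanced}
Let $(Q,M)$ be a tight extension of type $(s,u,w)$ with $M$ non-singular, and let $F$ be as in~\eqref{eq:standard}. Then $w=s+u-1$. Moreover, for every $(a,b)\in\V\times\U$ with $a\ne0$, the derivative $D_{(a,b)}F$ takes every value in $\W$ exactly twice.
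\end{proposition}
\begin{proof}
For $a\neq0$, the space $\img{M_a}$ has dimension $u$ and codimension $s-1$, so $w=s+u-1$. Let $(p,x)$ be in the kernel of $B_F((a,b),\cdot)$. By~\eqref{eq:polar} and (T2), we have $p\in\{0,a\}$. If $p=0$, then $M_a(x)=0$ and so $x=0$. If $p=a$, then $M_a(b+x)=0$ and so $x=b$. Hence the kernel is $\{0,(a,b)\}$, and the image has dimension $s+u-1=w$.
\end{proof}

For the rest of this section, we do not require $M$ to be non-singular. This makes the following recursion possible. A product in $\F_{2^s}$ takes care of (T2) for all pairs in $\F_{2^s}^2$ that are not on a common line through the origin. Every such line then gets its own copy of a smaller tight extension. Additional variables ensure that a copy contributes nothing to the corank at points outside its line.

\begin{proposition}
\label{prop:doubling}
If there is a tight extension of type $(s,u,w)$, then there is a tight extension of type $(2s,u',w')$, where
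\[
u'=(2^s+1)\big(u+s\lceil w/s\rceil\big)\qquad\text{and}\qquad w'=s+(2^s+1)\,w .
\]
\end{proposition}
\begin{proof}
Let $(Q,M)$ be the given extension, with spaces $\V,\U,\W$, and identify $\V$ with the field $\K=\F_{2^s}$. Put $e=\lceil w/s\rceil$ and fix a linear surjection $\theta\colon\K^e\to\W$. Let $\mathcal D$ be the set of the $2^s+1$ one-dimensional $\K$-subspaces of $\K^2$. For each $D\in\mathcal D$, fix $\K$-linear forms $t_D,\nu_D\colon\K^2\to\K$ such that $t_D$ is bijective on $D$ and $\ker\nu_D=D$. We define
\[
\V'=\K^2,\qquad \U'=\prod_{D\in\mathcal D}(\U\times\K^e),\qquad \W'=\K\times\prod_{D\in\mathcal D}\W .
\]
These spaces have the stated dimensions. For $p=(p_1,p_2)\in\K^2$, we put
\begin{align*}
Q'(p)&=\Big(p_1p_2,\ \big(Q(t_D(p))\big)_{D\in\mathcal D}\Big),\\
M'\big(p,(x_D,z_D)_{D\in\mathcal D}\big)&=\Big(0,\ \big(M(t_D(p),x_D)+\theta(\nu_D(p)\,z_D)\big)_{D\in\mathcal D}\Big).
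\end{align*}
Then $Q'$ has algebraic degree at most $2$ and $M'$ is bilinear.

Let $a\in\K^2$ be non-zero and let $D=\K a$. Different blocks of $M'_a$ depend on disjoint sets of variables. For $D'\ne D$, we have $\nu_{D'}(a)\neq0$, so block $D'$ runs through all of $\W$ as $z_{D'}$ varies. In block $D$, we have $\nu_D(a)=0$. Consequently,
\begin{equation}
\label{eq:image}
\img{M'_a}=\big\{(0,(y_{D'})_{D'\in\mathcal D})\in\W'\ \big|\ y_D\in\img{M_{t_D(a)}}\big\}.
\end{equation}
Since $t_D(a)\ne0$, this space has codimension $s+(s-1)=2s-1$. This proves (T1).

To prove (T2), let $p\in\K^2\setminus\{0,a\}$. If $p\notin D$, the first entry of $B_{Q'}(a,p)$ is $a_1p_2+a_2p_1\ne0$, whereas all values of $M'$ have first entry $0$. If $p\in D$, then $t_D(a)$ and $t_D(p)$ are distinct and non-zero. By~\eqref{eq:image}, block $D$ of any element of $\img{M'_a}+\img{M'_p}$ lies in $\img{M_{t_D(a)}}+\img{M_{t_D(p)}}$. Block $D$ of $B_{Q'}(a,p)$ is $B_Q(t_D(a),t_D(p))$, which is not in that space because $(Q,M)$ satisfies (T2). In both cases, $B_{Q'}(a,p)\notin\img{M'_a}+\img{M'_p}$.
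\end{proof}

\begin{corollary}
\label{cor:tower}
For every $s\in\{1,2,4,8,\dots\}$, there is a tight extension of type $(s,u,w)$ with $u\le s2^s$ and $w\le2^{s-1}-1$.
\end{corollary}
\begin{proof}
For $s=1$, take $\U=\W=\{0\}$. Then (T1) holds and (T2) is void. Now assume the claim for $s$, put $q=2^s$, and apply Proposition~\ref{prop:doubling}. Since $s\le q/2$, we get
\[
w'\le s+(q+1)(q/2-1)\le q^2/2-1 .
\]
Further, $s\lceil w/s\rceil\le w+s-1\le q-2$, and therefore
\[
u'\le(q+1)(sq+q-2)\le sq^2+q^2+(s-1)q\le 2sq^2 .\qedhere
\]
\end{proof}

\begin{remark}
\label{rem:small}
The recursion yields the types $(1,0,0)$, $(2,0,1)$, $(4,10,7)$, $(8,306,123)$, and so on. The second one is the product of two bits, which agrees with $t\mapsto t^3$ on $\F_4$ up to a linear function. Accordingly, the third one can be written as
\[
\F_4^2\times\F_4^5\to\F_4\times\ftwo^5,\qquad (p,z)\mapsto\Big(p_1p_2,\ \big(t_D(p)^3+\mathrm{Tr}(\nu_D(p)z_D)\big)_{D\in\mathcal D}\Big),
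\]
where $\mathrm{Tr}\colon\F_4\to\ftwo$ is the trace.
\end{remark}

\section{Quadratic Functions With Almost All Derivatives Balanced}
\label{sec:functions}
In order to apply Proposition~\ref{prop:balanced}, we have to remove the kernels of the mappings $M_a$ without changing the corank. For a single $a$, one simply appends a projection onto $\ker M_a$ to the output. This projection does not depend linearly on $a$. We therefore write it as a polynomial in $a$ and evaluate it by Horner's rule, with the intermediate results held in new variables. Each step is bilinear because squaring is linear in characteristic two.

\begin{proposition}
\label{prop:kernel}
Let $\dim\V=s$ and let $M\colon\V\times\U\to\W$ be bilinear of corank $c$. Put $\kappa=\dim\U-\dim\W+c$. There exist spaces $\U_1,\W_1$ with $\dim\U_1=(2^s-1)s\kappa$ and a non-singular bilinear mapping
\[
\widetilde M\colon\V\times(\U\times\U_1)\to\W\times\W_1
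\]
such that $\img{\widetilde M_a}=\img{M_a}\times\W_1$ for all $a\neq0$.
\end{proposition}
\begin{proof}
Put $q=2^s$ and identify $\V$ with $\K=\F_q$. For every $a\in\K^*$, the kernel of $M_a$ has dimension $\kappa$. We can thus choose a linear mapping $P_a\colon\U\to\ftwo^\kappa\subseteq\K^\kappa$ that is injective on $\ker M_a$. For $1\le i\le q-1$, define the linear mapping
\[
C_i\colon\U\to\K^\kappa,\qquad x\mapsto\sum_{b\in\K^*}b^{-i}P_b(x).
\]
For $a,b\in\K^*$, the sum $\sum_{i=1}^{q-1}(a/b)^i$ equals $1$ if $a=b$ and $0$ otherwise. Hence
\begin{equation}
\label{eq:interpolation}
P_a(x)=\sum_{i=1}^{q-1}a^iC_i(x)\qquad\text{for all }a\in\K^*,\ x\in\U .
\end{equation}

Let $\tau\colon\K^\kappa\to\ftwo^\kappa$ be a linear mapping that is the identity on $\ftwo^\kappa$. Let $\U_1=(\K^\kappa)^{q-1}$ and $\W_1=\ftwo^\kappa\times(\K^\kappa)^{q-1}$. For $y=(y_1,\dots,y_{q-1})\in\U_1$, and with the convention $y_q=0$, we define
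\[
\widetilde M\big(p,(x,y)\big)=\Big(M(p,x),\ \ \tau(p\,y_1),\ \ \big(p\,y_i+p\,C_i(x)+p^2y_{i+1}\big)_{1\le i\le q-1}\Big).
\]
This mapping is bilinear.

Suppose that $a\ne0$ and $\widetilde M_a(x,y)=0$. Dividing the last $q-1$ entries by $a$ gives $y_i=C_i(x)+a\,y_{i+1}$ for all $i$. By~\eqref{eq:interpolation}, it follows that $a\,y_1=P_a(x)$. The second entry now yields $P_a(x)=0$, and the first one yields $x\in\ker M_a$. So $x=0$, and then $y=0$. This shows that $\widetilde M$ is non-singular.

Finally, $\img{\widetilde M_a}$ is contained in $\img{M_a}\times\W_1$. The former space has dimension $\dim\U+\dim\U_1$ and the latter has dimension $(\dim\U-\kappa)+(\kappa+\dim\U_1)$, so they are equal.
\end{proof}

We can now prove our main result on vectorial Boolean functions.

\begin{theorem}
\label{thm:main}
Let $s\ge2$ be a power of two and let $n\ge s^24^s+2s$. There exist a quadratic function $F\colon\ftwo^n\to\ftwo^{n-1}$ and a subspace $X\subseteq\ftwo^n$ of codimension $s$ such that, for every $\alpha\in\ftwo^n\setminus X$ and every $\beta\in\ftwo^{n-1}$, the equation
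\[
F(x)+F(x+\alpha)=\beta
\]
has exactly two solutions.
\end{theorem}
\begin{proof}
Let $(Q,M)$ be the tight extension of type $(s,u,w)$ from Corollary~\ref{cor:tower}, and let $\widetilde M$ be given by Proposition~\ref{prop:kernel}. Since $\kappa\le u\le s2^s$, the dimension $n_0$ of $\V\times\U\times\U_1$ satisfies
\[
n_0=s+u+(2^s-1)s\kappa\le s+s2^su\le s+s^24^s .
\]
So $m\coloneqq n-n_0\ge s$, and there is a linear injection $\iota\colon\V\to\F_{2^m}$. We define
\[
Q^*(p)=(Q(p),0,0)\qquad\text{and}\qquad M^*\big(p,(x,y,z)\big)=\big(\widetilde M(p,(x,y)),\ \iota(p)z\big)
\]
for $(x,y,z)\in\U\times\U_1\times\F_{2^m}$, both with values in $\W\times\W_1\times\F_{2^m}$. Then $M^*$ is non-singular, and $\img{M^*_a}=\img{M_a}\times\W_1\times\F_{2^m}$ for $a\neq0$. Thus, $(Q^*,M^*)$ satisfies (T1). Projecting onto $\W$ shows that it satisfies (T2). The result follows from Proposition~\ref{prop:balanced}, with $X$ being the subspace defined by $p=0$.
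\end{proof}

For instance, $s=4$ gives $\kappa=6$ and $n_0=374$. We obtain a quadratic function from $\ftwo^{374}$ to $\ftwo^{373}$ whose derivative is balanced for $15/16$ of all vectors $\alpha$.

\subsection{Consequences for the Linearity of APN Functions}
In the language of~\cite{BLP}, Theorem~\ref{thm:main} reads as follows.

\begin{corollary}
\label{cor:apn}
Let $\varepsilon>0$ and let $n$ be sufficiently large.
\begin{enumerate}
\item For every Boolean function $h\colon\ftwo^n\to\ftwo$, there is a function $\ftwo^n\to\ftwo^n$ that has $h$ as a coordinate and is APN in at least $(1-\varepsilon)2^n$ directions. For $h=0$, it can be chosen quadratic, and its linearity is $2^n$.
\item There exist a quadratic $G\colon\ftwo^n\to\ftwo^n$ and a linear $L\colon\ftwo^n\to\ftwo^n$ such that, for all $\alpha$ outside a subspace of size at most $\varepsilon2^n$, the function $G$ is APN in direction $\alpha$ and $\langle\pi_G(\alpha),L(\alpha)\rangle=1$.
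\end{enumerate}
\end{corollary}
\begin{proof}
Fix a power of two $s\geq2$ with $2^{1-s}\le\varepsilon$. For the first statement, take $x\mapsto(F(x),h(x))$ with $F$ as in Theorem~\ref{thm:main}.

For the second statement, apply Theorem~\ref{thm:main} in dimension $n+1$, and choose coordinates $(x,y)\in\ftwo^n\times\ftwo$ such that $X\subseteq\ftwo^n\times\{0\}$. After adding a linear function, we have $F(x,y)=G(x)+yL(x)$ with $L$ linear. For $(\alpha,0)\notin X$, the mapping
\[
(x,y)\mapsto B_F\big((\alpha,0),(x,y)\big)=B_G(\alpha,x)+yL(\alpha)
\]
has kernel $\{(0,0),(\alpha,0)\}$. Hence the image of $B_G(\alpha,\cdot)$ is a hyperplane that does not contain $L(\alpha)$. It remains to note that $\lvert X\rvert=2^{n+1-s}\le\varepsilon2^n$.
\end{proof}

\begin{remark}
By the first statement, the APN condition in all but an $\varepsilon$-fraction of the directions imposes no restriction on a single component. Any non-trivial bound on the linearity of APN functions, such as the one asked for in~\cite{BK}, must therefore use the remaining directions. Our function $F$ behaves as badly as possible in those directions, since it is affine on every coset of $X$.
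\end{remark}

\section{Linear Covering Codes}
\label{sec:codes}
Let $F$ and $X$ be as in Theorem~\ref{thm:main}. The sums of two points of the graph of $F$ cover all of $\ftwo^{2n-1}$ outside the subspace $X\times\ftwo^{n-1}$. That subspace is small enough to be covered by the following crude observation.

\begin{lemma}
\label{lem:patch}
Every vector space $Z$ of dimension $d$ has a subset $S$ with $\lvert S\rvert\le2R\cdot2^{d/R}$ such that every element of $Z$ is a sum of $R$ elements of $S$.
\end{lemma}
\begin{proof}
Write $Z$ as a direct sum of $R$ subspaces of dimension at most $\lceil d/R\rceil$, and let $S$ be their union.
\end{proof}

\subsection{Odd Redundancy}

\begin{proposition}
\label{prop:odd}
Let $s\ge2$ be a power of two and let $n\ge s^24^s+2s$. Then
\[
\ell_2(2n-1,2)\le2^n\Big(1+\tfrac32\cdot2^{-s/2}\Big).
\]
\end{proposition}
\begin{proof}
Let $F$ and $X$ be as in Theorem~\ref{thm:main}, and let $\Gamma=\{(x,F(x))\mid x\in\ftwo^n\}$. Every $(\alpha,\beta)$ with $\alpha\notin X$ lies in $\Gamma+\Gamma$. The remaining vectors form a subspace of dimension $2n-1-s$. We write it as $Z_1\oplus Z_2$ with $\dim Z_1=n-s/2$ and $\dim Z_2=n-s/2-1$, and we take $S=\Gamma\cup Z_1\cup Z_2$.
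\end{proof}

The choice $s=8$ gives $f(2)\le(35/32)^2<1.197$, and letting $s$ grow already proves $f(2)=1$.

\subsection{Even Redundancy}
For even $r$, the optimal length is about $\sqrt2$ times a power of two. We reach it by replacing each of the $2^s$ affine pieces of $\Gamma$ by its product with a suitable subset of a space of odd dimension. The factor $\sqrt2$ comes from the following result.

\begin{lemma}[Kabatyanskii and Panchenko~\cite{KP}]
\label{lem:kp}
As $N\to\infty$ through all integers, the smallest size of a (not necessarily linear) code in $\ftwo^N$ with covering radius $1$ is $(1+o(1))\,2^N/(N+1)$.
\end{lemma}

\begin{corollary}
\label{cor:factor}
For every $\varepsilon>0$, there exist an odd integer $c$ and sets $A_0,A_1\subseteq\ftwo^c$, each of size at most $(1+\varepsilon)2^{c/2}$, such that $A_0+A_1=\ftwo^c$.
\end{corollary}
\begin{proof}
For a large integer $k$, let $N+1=\lceil2^{k+1/2}\rceil$. Let $H\subseteq\ftwo^N$ be the set of vectors of weight at most $1$, and let $C$ be a smallest set with $H+C=\ftwo^N$. Put $c=2N-1$ and
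\[
A_0=H\times\ftwo^{N-k-1}\times\{0\},\qquad A_1=C\times\{0\}\times\ftwo^{k}.
\]
Then $A_0+A_1=\ftwo^c$. By Lemma~\ref{lem:kp}, both sets have size $(1+o(1))2^{N-1/2}$ as $k\to\infty$.
\end{proof}

We need $2^s$ sets, any two of which behave like $A_0$ and $A_1$. To find them, we again start with too many variables and then apply Proposition~\ref{prop:kernel}.

\begin{proposition}
\label{prop:spread}
Let $\V\neq\{0\}$ be a vector space and let $\varepsilon>0$. There exist an odd integer $t$ and sets $Y_p\subseteq\ftwo^t$, $p\in\V$, each of size at most $(1+\varepsilon)2^{t/2}$, such that $Y_p+Y_{p'}=\ftwo^t$ whenever $p\neq p'$.
\end{proposition}
\begin{proof}
Let $c,A_0,A_1$ be as in Corollary~\ref{cor:factor}, and put $m=\max(\lvert A_0\rvert,\lvert A_1\rvert)$. For $j\in\ftwo$, list the elements of $A_j$ as $\xi_{j,1},\dots,\xi_{j,m}$, with repetitions if necessary. With $a$ running through the non-zero elements of $\V$, we define
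\[
\W=\prod_{a}\ftwo^c,\qquad \U=\prod_{a}\{x_a\in\mathcal L(\V,\ftwo^c)\mid x_a(a)=0\},\qquad M(p,x)=(x_a(p))_a .
\]
Two distinct non-zero vectors are linearly independent over $\ftwo$. Hence $\img{M_a}$ consists of all elements of $\W$ whose block with index $a$ is zero, and $M$ has corank $c$.

Proposition~\ref{prop:kernel} gives a non-singular $\widetilde M\colon\V\times\widetilde\U\to\widetilde\W$, where $\widetilde\U=\U\times\U_1$ and $\widetilde\W=\W\times\W_1$, such that $\img{\widetilde M_a}$ consists of all elements of $\widetilde\W$ whose block with index $a$ is zero. If $d=\dim\widetilde\U$, then $\dim\widetilde\W=d+c$. So $t\coloneqq\dim(\widetilde\U\times\widetilde\W)=2d+c$ is odd.

For each $a\ne0$, choose a linear form $\lambda_a\colon\V\to\ftwo$ with $\lambda_a(a)=1$. For $p\in\V$ and $1\le i\le m$, let $\eta_{p,i}=\big((\xi_{\lambda_a(p),i})_a,\ 0\big)\in\W\times\W_1$, and put
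\[
Y_p=\big\{\big(x,\ \eta_{p,i}+\widetilde M(p,x)\big)\ \big|\ x\in\widetilde\U,\ 1\le i\le m\big\}.
\]
Then $\lvert Y_p\rvert\le m2^d\le(1+\varepsilon)2^{t/2}$.

Now let $a=p+p'\neq0$ and $(b,w)\in\widetilde\U\times\widetilde\W$. We have $(b,w)\in Y_p+Y_{p'}$ if and only if there are $x,i,i'$ with
\[
\widetilde M(a,x)=w+\widetilde M(p',b)+\eta_{p,i}+\eta_{p',i'} .
\]
Since $\lambda_a(p)\ne\lambda_a(p')$, the block with index $a$ of $\eta_{p,i}+\eta_{p',i'}$ runs through $A_0+A_1=\ftwo^c$ as $i$ and $i'$ vary. We can therefore choose $i,i'$ such that this block of the right-hand side vanishes. The right-hand side then lies in $\img{\widetilde M_a}$, so a suitable $x$ exists.
\end{proof}

\begin{theorem}
\label{thm:radius2}
As $r\to\infty$, we have $\ell_2(r,2)=(1+o(1))\,2^{(r+1)/2}$. In particular, $f(2)=1$.
\end{theorem}
\begin{proof}
The lower bound is~\eqref{eq:sphere}, and the upper bound for odd $r$ follows from Proposition~\ref{prop:odd}. To treat even $r$, fix $\varepsilon>0$ and a power of two $s\ge2$. Let $t$ and $(Y_p)_{p\in\ftwo^s}$ be given by Proposition~\ref{prop:spread} for $\V=\ftwo^s$. Every sufficiently large even $r$ can be written as $r=2n-1+t$ with $n\ge s^24^s+2s$. Let $F$ and $X$ be as in Theorem~\ref{thm:main}, and let $\rho\colon\ftwo^n\to\ftwo^s$ be linear with kernel $X$. The set
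\[
S_0=\{(x,F(x),y)\mid x\in\ftwo^n,\ y\in Y_{\rho(x)}\}\subseteq\ftwo^r
\]
has size at most $(1+\varepsilon)2^{n+t/2}=(1+\varepsilon)2^{(r+1)/2}$.

Consider a vector $(\alpha,\beta,\gamma)$ with $\alpha\notin X$. There is an $x$ with $F(x)+F(x+\alpha)=\beta$. Since $\rho(x)\ne\rho(x+\alpha)$, we also have $\gamma\in Y_{\rho(x)}+Y_{\rho(x+\alpha)}$. Hence $(\alpha,\beta,\gamma)\in S_0+S_0$. The remaining vectors form a subspace of dimension $r-s$, so Lemma~\ref{lem:patch} gives
\[
\ell_2(r,2)\le\big(1+\varepsilon+4\cdot2^{-s/2}\big)\,2^{(r+1)/2}.
\]
As $\varepsilon$ and $s$ are arbitrary, the result follows.
\end{proof}

\subsection{The Case of Radius Three}
Two copies of the graph of $F$ that share their output coordinates give a code of covering radius $3$.

\begin{theorem}
\label{thm:radius3}
As $n\to\infty$, we have $\ell_2(3n,3)\le(1+o(1))\,2^{n+1}$. In particular, $f(3)\le4/3$.
\end{theorem}
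\begin{proof}
Let $s$, $F$ and $X$ be as in Theorem~\ref{thm:main}. In the $3n$-dimensional space $\ftwo\times\ftwo^n\times\ftwo^n\times\ftwo^{n-1}$, consider the $2^{n+1}$ vectors
\[
v_x=(1,x,0,F(x))\qquad\text{and}\qquad v'_x=(0,0,x,F(x)),\qquad x\in\ftwo^n .
\]
If $\beta\notin X$, then $(1,\alpha,\beta,\gamma)=v_\alpha+v'_x+v'_{x+\beta}$, where $x$ solves $D_\beta F(x)=\gamma+F(\alpha)$. If $\alpha\notin X$, then $(0,\alpha,\beta,\gamma)=v_x+v_{x+\alpha}+v'_\beta$, where $x$ solves $D_\alpha F(x)=\gamma+F(\beta)$. All other vectors lie in one of the two subspaces defined by $\alpha\in X$ and by $\beta\in X$, each of dimension $3n-s$. Applying Lemma~\ref{lem:patch} to both gives
\[
\ell_2(3n,3)\le2^{n+1}\big(1+6\cdot2^{-s/3}\big).
\]
Since $s$ can be arbitrarily large, the first claim follows, and $f(3)\le2^3/3!=4/3$.
\end{proof}

\section{Open Problems}
\label{sec:open}
We close with some questions that our methods do not answer.

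\begin{openproblem}
In Theorem~\ref{thm:main}, the codimension of $X$ is at most logarithmic in $n$. Determine how large it can be. In particular, decide whether it can grow linearly with $n$.
\end{openproblem}

\begin{openproblem}
Decide whether Equation~\eqref{eq:criterion} can hold for a fraction $1-o(1)$ of all $\alpha$ when $G$ is a quadratic function that is APN in \emph{every} direction.
\end{openproblem}

\begin{openproblem}
Determine $f(R)$ for $R\ge3$, and decide whether Theorem~\ref{thm:radius2} has an analogue over every finite field.
\end{openproblem}

\end{document}
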